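\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Frozen signatures and the flip graph of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_n$ be the $n$-dimensional cube. Its triangulations are the vertices of a graph whose edges are the bistellar flips. This graph is known to be connected for $n\le 4$. We prove that it is disconnected for every $n\ge 8$, and that the number of its components grows at least doubly exponentially in $n$. Our triangulations are unimodular, so the toric Hilbert scheme of the Segre variety $(\mathbb{P}^1)^n$ is also disconnected for $n\geq 8$. The method has an analogue for Lawrence polytopes, whose triangulations are encoded by circuit signatures subject to a local condition. We attach a signature to a triangulation of the cube and find a part of it that no flip can change. This part is built from the Hamming code and a tournament on seven points. The same data give a $d$-dimensional Lawrence polytope with $d+6$ vertices whose flip graph is disconnected.
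\end{abstract}

\maketitle

\section{Introduction}

The definitions and statements are collected in this section, together with their background and some questions. The proofs begin in Section~\ref{sec:frozen}.

\subsection{Overview}
The \emph{flip graph} of a polytope has one vertex for each triangulation and one edge for each bistellar flip. The regular triangulations all lie in one component, by the work of Gelfand, Kapranov, and Zelevinsky \cite{GKZ}. Santos \cite{S00,S05,S06} showed that there can be other components. His examples were designed for this purpose, and the question remained for classical polytopes such as products of two simplices and cubes; see the book \cite{DRS} for background. Liu \cite{Liu1} settled the first case by showing that the flip graph of $\Delta^4\times\Delta^N$ is disconnected for large $N$.

This paper settles the second case. Write $Q_n=[0,1]^n$. All triangulations of $Q_3$ are regular. De Loera \cite{DL} found a non-regular triangulation of $Q_4$, and Pournin \cite{Pou} proved that the flip graph of $Q_4$ is nevertheless connected. To our knowledge, connectivity was undecided for every $n\ge5$. We prove that it fails for every $n\ge 8$. The dimensions $5$, $6$, and $7$ remain open.

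Our setting resembles Ding's description \cite{Ding} of the triangulations of a \emph{Lawrence polytope} by \emph{circuit signatures}. There the regular triangulations correspond to the \emph{acyclic} signatures, which satisfy a global condition. For a graph, an arbitrary triangulation corresponds to a \emph{triangulating} signature, which only has to satisfy a condition on triples of cycles. We look for a set of signs in which each member is forced by the others through such a local condition. A flip changes one sign at a time, so it cannot change any member of the set. We call such a set \emph{frozen}.

Applied directly to Lawrence polytopes, the same idea gives a second result. The flip graph of a $d$-polytope with at most $d+4$ vertices is connected, by a theorem of Azaola and Santos \cite{AS}. The smallest excess over the dimension that we know of in a disconnected example is $11$, for a set of $17$ points in $\R^6$ \cite{S06}. We lower it to $6$.

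The remaining parts are as follows.
\begin{enumerate}
\item[\ref{sub:flips}] We recall triangulations and flips.
\item[\ref{sub:signatures}] We recall signatures and Lawrence polytopes.
\item[\ref{sub:framework}] We attach an orientation to a triangulation of a cube and define frozen orientations.
\item[\ref{sub:hamming}] We construct a frozen orientation.
\item[\ref{sub:main}] We state the results on cubes.
\item[\ref{sub:few}] We state the result on polytopes with $d+6$ vertices.
\item[\ref{sub:motivation}] We compare our method with \cite{Ding,S05,Liu1}.
\item[\ref{sub:open}] We list some open questions.
\item[\ref{sec:frozen}] We prove the results in Section~\ref{sub:framework}.
\item[\ref{sec:cube}] We prove the results in Sections~\ref{sub:hamming} and~\ref{sub:main}.
\item[\ref{sec:lawrence}] We prove the result in Section~\ref{sub:few}.
\end{enumerate}

\subsection{Notation and terminology: triangulations and flips}\label{sub:flips}
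Let $V$ be a finite set of points in a real vector space. An \emph{expression} of a point $x$ is a way of writing $x$ as a convex combination of $V$. Its \emph{support} is the set of points with a positive coefficient.

A \emph{simplicial complex} on $V$ is a family $K$ of subsets of $V$, closed under taking subsets, such that each point has at most one expression with support in $K$. This is a restatement of the usual requirement that the members of $K$ span simplices meeting in common faces. We denote the union of these simplices by $|K|$.

Let $P$ be a polytope with vertex set $V$. A \emph{triangulation} of $P$ is a simplicial complex $T$ on $V$ with $|T|=P$. The members of $T$ that lie in a face $G$ of $P$ form a triangulation of $G$. We call $T$ \emph{regular} if it is the projection of the lower faces of the polytope obtained by lifting $V$ with a height function $h:V\to\R$. A simplex with integer vertices is \emph{unimodular} if the differences of its vertices generate the group of all integer vectors parallel to it. Its faces are then unimodular too. A complex is unimodular if all of its simplices are.

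A \emph{circuit} of $P$ is a minimal affinely dependent set $Z\subseteq V$. The signs of the dependence split it as $Z=Z^+\sqcup Z^-$. Suppose that the sets $Z\setminus\{z\}$, for $z\in Z^+$, all belong to $T$ and have the same link $L$ in $T$. The \emph{flip} on $Z$ removes the simplices $A\cup\lambda$ with $Z^-\subseteq A\subsetneq Z$ and $\lambda\in L$, and inserts those with $Z^+\subseteq A\subsetneq Z$ and $\lambda\in L$. The result is a triangulation $T'$; see \cite[Section 4.4]{DRS}. We use only the following property:
\begin{equation}\label{eq:flip}
\text{every member of $T$ that is not in $T'$ contains $Z^-$.}
\end{equation}

We write $I=[0,1]$. A two-dimensional face of a cube is called a \emph{square}.

\subsection{Notation and terminology: signatures and Lawrence polytopes}\label{sub:signatures}
Let $A$ be a real matrix with $N$ columns, none of them zero. The \emph{Lawrence polytope} $\Lambda(A)$ is the convex hull of the columns $P_1,\dots,P_N,P_{-1},\dots,P_{-N}$ of
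\[
\begin{pmatrix} A & 0\\ \mathrm{Id}_N & \mathrm{Id}_N\end{pmatrix}.
\]
All $2N$ columns are vertices, and $\dim\Lambda(A)=2N-1-\dim\ker A$.

A \emph{flat} is a subspace of $\ker A$ obtained by setting some coordinates equal to zero. The one-dimensional flats are spanned by the nonzero vectors of minimal support in $\ker A$. A \emph{circuit signature} chooses one of the two rays in each one-dimensional flat.

The affine dependences among the vertices of $\Lambda(A)$ are the relations $\sum_i c_i(P_i-P_{-i})=0$ with $c\in\ker A$. So the circuits of $\Lambda(A)$ correspond to the one-dimensional flats $\R c$, and the two parts of such a circuit are $Z(c)$ and $Z(-c)$, where
\[
Z(c)=\{P_i:c_i>0\}\cup\{P_{-i}:c_i<0\}.
\]
Each circuit is the vertex set of a face of $\Lambda(A)$. Hence a triangulation $T$ contains exactly one of $Z(c)$ and $Z(-c)$. Let $\sigma_T$ be the signature that chooses the ray of $c$ when $Z(c)\in T$.

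\begin{definition}
A circuit signature is \emph{triangulating} if, in every two-dimensional flat, the chosen rays lie in an open half-plane.
\end{definition}

\begin{theorem}[\cite{S02}, {\cite[Theorem 7.1.8]{BLSWZ}}]\label{thm:dictionary}
The map $T\mapsto\sigma_T$ is a bijection from the triangulations of $\Lambda(A)$ to the triangulating circuit signatures.
\end{theorem}

This combines Santos's correspondence between triangulations of Lawrence polytopes and generic liftings with Las Vergnas's criterion for a signature to come from a lifting. The name ``triangulating'' is from \cite{Ding}, where the correspondence is developed for regular matroids by means of atlases. For a graph the condition says that no three chosen directed cycles add up to zero, a criterion credited there to Nenashev. See \cite[Section 5]{BSY} for the agreement of the two approaches.

\begin{example}[Prisms]\label{ex:prism}
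Let $A=(1\ \cdots\ 1)$, which represents a graph with two vertices and $N$ parallel edges. Then $\Lambda(A)$ is the prism $\Delta^{N-1}\times I$. Its circuits are the squares $uv\times I$, where $uv$ is an edge of the simplex. A signature is a tournament on the vertices of the simplex, and it is triangulating exactly when it has no directed triangle.
\end{example}

\subsection{The framework: frozen orientations}\label{sub:framework}
Most circuits of a cube are not faces, and a triangulation need not give them a sign. The squares are faces, and we use those that are parallel to the last coordinate. In this subsection, $P$ is a polytope with a face that is affinely identified with $Q_m\times I$. The main case is $P=Q_{m+1}$.

\begin{definition}
Let $T$ be a triangulation of $P$. For each edge $uv$ of $Q_m$, exactly one diagonal of the square $uv\times I$ belongs to $T$. We orient the edge as $u\to v$ if this diagonal is $\{(u,0),(v,1)\}$. The resulting orientation of the graph of $Q_m$ is denoted by $O(T)$.
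\end{definition}

We regard an orientation as a set of arcs. A \emph{partial orientation} is a set of arcs with at most one arc on each edge.

\begin{definition}
A \emph{detour} of an arc $u\to v$ is a directed path $u\to a\to b\to v$, where $u,a,b,v$ are the vertices of a square of $Q_m$. A partial orientation $F$ is \emph{frozen} if every arc of $F$ has a detour in $F$.
\end{definition}

\begin{theorem}\label{thm:frozen}
Let $T$ be a triangulation of $P$.
\begin{enumerate}
\item No square of $Q_m$ is a directed cycle in $O(T)$.
\item If $T$ is regular, then $O(T)$ is acyclic.
\item Suppose that $O(T)$ contains a nonempty frozen partial orientation $F$. Then $F\subseteq O(T')$ for every $T'$ in the flip component of $T$, and this component contains no regular triangulation.
\end{enumerate}
\end{theorem}

Frozen orientations of this kind do not exist in low dimension.

\begin{proposition}\label{prop:small}
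If $m\le 6$, then no $O(T)$ contains a nonempty frozen partial orientation.
\end{proposition}

Table~\ref{table} compares the two settings.

\begin{table}[ht]
\centering
\begin{tabular}{|l||c|c|}
\hline
 & Lawrence polytope & $Q_m\times I$\\
\hline
what receives a sign & every circuit & every square $uv\times I$\\
\hline
regular triangulation & acyclic signature & acyclic orientation\\
\hline
any triangulation & triangulating signature & no directed square\\
\hline
a sign is forced by & two rays in a common flat & a detour\\
\hline
\end{tabular}
\medskip
\caption{Signatures of triangulations. For the cube, we use the two middle rows only as necessary conditions.}
\label{table}
\end{table}

\subsection{A frozen orientation from the Hamming code}\label{sub:hamming}
Let $\F_8=\F_2(\alpha)$ with $\alpha^3=\alpha+1$. For distinct nonzero $x,y\in\F_8$, write
\begin{equation}\label{eq:tournament}
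x\to y\quad\text{if}\quad y/x\in\{\alpha^3,\alpha^5,\alpha^6\}.
\end{equation}
The inverses of these three elements are $\alpha^4,\alpha^2,\alpha$, so this is a tournament. It is the Paley tournament on seven points.

Index the coordinates of $Q_7$ by $0,\dots,6$. The \emph{syndrome} of a vertex $u$ is
\[
s(u)=\sum_{i=0}^6u_i\alpha^i\in\F_8.
\]
The vertices of syndrome zero form the Hamming code. Let $S$ be the set of the other $112$ vertices. Adjacent vertices have different syndromes, so the following definition makes sense.

\begin{definition}
The partial orientation $F_H$ of $Q_7$ consists of the arcs $u\to v$ such that $uv$ is an edge, $u,v\in S$, and $s(u)\to s(v)$.
\end{definition}

\begin{example}
The arc $1000000\to1100000$ has the detour
\[
1000000\to1010000\to1110000\to1100000.
\]
The syndromes along this path are $1,\alpha^6,\alpha^5,\alpha^3$.
\end{example}

\begin{theorem}\label{thm:hamming}
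The partial orientation $F_H$ is frozen, and there is a unimodular triangulation $T$ of $Q_8$ with $F_H\subseteq O(T)$.
\end{theorem}

\subsection{The flip graph of the cube}\label{sub:main}
We can now state the main result.

\begin{theorem}\label{thm:main}
For every $n\ge8$, the flip graph of $Q_n$ is disconnected. More precisely, let $k=\lceil 2^{n-9}\rceil$. At least $2^k$ components contain a unimodular triangulation and no regular triangulation.
\end{theorem}

The obstruction survives in any polytope that has the cube as a face.

\begin{corollary}\label{cor:faces}
If a polytope has a face affinely isomorphic to $Q_8$, then its flip graph is disconnected. This applies to every product of eight polytopes of positive dimension. For $r\ge16$, it also applies to the permutohedron of order $r$ and to the Birkhoff polytope of $r\times r$ matrices.
\end{corollary}

The toric ideal of the configuration $\{0,1\}^n\times\{1\}$ is the ideal of the Segre embedding of $(\mathbb{P}^1)^n$. Let $\mathcal{H}_n$ be the \emph{toric Hilbert scheme} of this configuration over $\mathbb{C}$. It parametrizes the ideals with the same $\mathbb{Z}^{n+1}$-graded Hilbert function as the toric ideal.

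\begin{corollary}\label{cor:hilbert}
For $n\ge8$, the scheme $\mathcal{H}_n$ has at least $2^k+1$ connected components, where $k=\lceil 2^{n-9}\rceil$.
\end{corollary}

\subsection{Lawrence polytopes with few vertices}\label{sub:few}
The arcs of $F_H$ can also be turned into frozen rays of a circuit signature with $\dim\ker A=5$.

\begin{theorem}\label{thm:few}
There is a Lawrence polytope of dimension $d=4026$ with $d+6$ vertices whose flip graph is disconnected.
\end{theorem}

In view of \cite{AS}, the only excess that remains undecided is $5$. We have not tried to make $d$ small.

\subsection{Motivations and earlier work}\label{sub:motivation}
We explain which ideas are borrowed.

\subsubsection{Signatures}
From \cite{Ding} we take the language for recording a triangulation by signs on circuits, and for describing the gap between acyclic and triangulating signatures. That paper uses the gap to construct new bijections for graphs and does not study flips. We build our triangulation of the cube from the Lawrence polytopes of Example~\ref{ex:prism}. Their signatures are triangulating on each prism, but together they are not acyclic. The proof of Theorem~\ref{thm:few} takes place entirely among signatures.

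\subsubsection{Locally acyclic orientations}
The closest earlier work is Santos's paper \cite{S05}. He triangulates $|K|\times I$ by orienting the edges of a simplicial complex $K$ without directed triangles. He then obtains disconnected flip graphs in dimension five from orientations in which no edge can be reversed. Lemma~\ref{lem:prism} is his construction, and Theorem~\ref{thm:frozen} is an analogue for squares of his argument for triangles. Liu \cite{Liu1,Liu2} also uses families of circuits that block one another's flips. More recently, Gu and Knauer \cite{GK} proved that the mutation graph of uniform oriented matroids can be disconnected.

These results do not apply to cubes. A cube has no triangular faces. The polytope $\Delta^4\times\Delta^N$ is spanned by vertices of a cube, but it is not a face, so flips can use the other vertices.

The new ingredient here is the orientation $F_H$, together with the fact that the faces of $Q_7$ that avoid the Hamming code are simple enough to be triangulated by hand. To extend the triangulation to the remaining faces we use the standard pulling procedure.

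\subsection{Open questions}\label{sub:open}

\subsubsection{The remaining dimensions}
By Proposition~\ref{prop:small}, dimension eight is the limit of our method.

\noindent\textbf{Question 1.} Is the flip graph of $Q_n$ connected for $n=5,6,7$?

\subsubsection{Few vertices}
The proof of Theorem~\ref{thm:few} needs room for many lines in projective three-space that mostly avoid one another. There is no such room in the projective plane.

\noindent\textbf{Question 2.} Is the flip graph of every $d$-polytope with $d+5$ vertices connected?

\subsubsection{Subdivisions}
A polyhedral subdivision may leave many squares uncut at once, so frozen orientations give no obstruction for subdivisions.

\noindent\textbf{Question 3.} Is the poset of proper subdivisions of $Q_n$ connected for all large $n$?

\section{The proofs of Theorem~\ref{thm:frozen} and Proposition~\ref{prop:small}}\label{sec:frozen}

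Throughout this section, $P$ is a polytope with a face $Q_m\times I$.

\subsection{Preliminaries}

\begin{lemma}\label{lem:one}
If two triangulations $T$ and $T'$ of $P$ differ by a flip, then $O(T)$ and $O(T')$ differ on at most one edge.
\end{lemma}

\begin{proof}
Let $Z^-$ be as in \eqref{eq:flip}. No vertex of $P$ is a convex combination of other vertices, so $|Z^-|\ge2$. Suppose that the orientations differ on the edge $uv$. Then a diagonal of $uv\times I$ belongs to $T$ and not to $T'$. By \eqref{eq:flip}, this diagonal equals $Z^-$. Hence $Z^-$ determines the edge $uv$.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $F$ be a nonempty frozen partial orientation. The arcs of $F$ that lie on directed cycles of $F$ form a nonempty frozen partial orientation.
\end{lemma}

\begin{proof}
Replacing an arc by its detour makes a directed walk longer. So $F$ contains arbitrarily long directed walks, and hence a directed cycle. If an arc lies on a closed directed walk, then the same replacement puts the three arcs of its detour on a closed directed walk. Each of them therefore lies on a directed cycle.
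\end{proof}

\subsection{Proof of Theorem~\ref{thm:frozen}}

\begin{proof}[Proof of Theorem~\ref{thm:frozen}]
(1) Suppose that $u_1\to u_2\to u_3\to u_4\to u_1$ is a directed square $R$ in $O(T)$. We read indices modulo $4$. By the definition of $O(T)$,
\begin{equation}\label{eq:wrong}
\{(u_{j+1},0),(u_j,1)\}\notin T\quad\text{for all }j.
\end{equation}
Consider the restriction of $T$ to the three-dimensional cube $R\times I$. After shifting the indices, we may assume that the bottom square is cut into the triangles $\{u_1,u_2,u_3\}\times\{0\}$ and $\{u_3,u_4,u_1\}\times\{0\}$. Each triangle lies in a tetrahedron whose fourth vertex has the form $(u_j,1)$.

For the first triangle, \eqref{eq:wrong} gives $j+1\notin\{1,2,3\}$, so $j=3$. For the second, it gives $j+1\notin\{3,4,1\}$, so $j=1$. Thus $T$ contains both $\{(u_1,0),(u_3,1)\}$ and $\{(u_3,0),(u_1,1)\}$. These two segments have the same midpoint, which is impossible in a simplicial complex.

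(2) Let $h$ be a height function for $T$, and put $g(u)=h(u,1)-h(u,0)$. In each square, $T$ uses the diagonal with the smaller sum of heights. So $u\to v$ implies
\[
h(u,0)+h(v,1)<h(v,0)+h(u,1),
\]
that is, $g(v)<g(u)$. Hence there is no directed cycle.

(3) For the first claim, it suffices to treat a triangulation $T'$ obtained from $T$ by one flip. Suppose that an arc $u\to v$ of $F$ is reversed in $O(T')$. Let $u\to a\to b\to v$ be a detour in $F$. By Lemma~\ref{lem:one}, its three arcs belong to $O(T')$. Together with $v\to u$ they form a directed square, contrary to (1).

By Lemma~\ref{lem:cycle}, $F$ contains a directed cycle. So the second claim follows from the first one and (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Suppose that $F\subseteq O(T)$ is nonempty and frozen. By Lemma~\ref{lem:cycle}, we may assume that every vertex incident to $F$ has both an incoming and an outgoing arc in $F$.

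Fix such a vertex $u$. Send each arc $u\to v$ of $F$ to the first arc $u\to a$ of a chosen detour $u\to a\to b\to v$ in $F$. This map has no fixed point. It does not exchange two arcs either, because a detour of $u\to a$ through $v$ would be $u\to v\to b\to a$, whereas $b\to v$ is in $F$. So $u$ has at least three outgoing arcs in $F$. Using the last arcs of detours, we see in the same way that $u$ has at least three incoming arcs. Hence $m\ge6$.

If $m=6$, then all six edges at $u$ are oriented by $F$. Since the graph of $Q_6$ is connected, $F=O(T)$, and every vertex has exactly three outgoing arcs. So each vertex is a source in exactly three squares, and at most $3\cdot 64=192$ squares have a source. But $Q_6$ has $240$ squares, and a square without a source is a directed cycle. This contradicts Theorem~\ref{thm:frozen}(1).
\end{proof}

\section{The Hamming code and triangulations of the cube}\label{sec:cube}

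We first reduce the construction of a triangulation to a problem on a subcomplex of $Q_m$. We then solve this problem for the complement of the Hamming code.

For a set $W$ of vertices of a polytope, let $X(W)$ be the set of faces all of whose vertices lie in $W$. A \emph{triangulation of $X(W)$} is a simplicial complex $K$ on $W$ such that $|K|$ is the union of the faces in $X(W)$ and each member of $K$ lies in one of these faces. It restricts to a triangulation of each face in $X(W)$.

\subsection{From an oriented complex to a triangulation}
The first lemma glues the prisms of Example~\ref{ex:prism}. It is used in \cite{S05}, and we include a proof for completeness.

\begin{lemma}\label{lem:prism}
Let $K$ be a simplicial complex whose edges are oriented so that no triangle of $K$ is a directed cycle. Let $\widehat K$ consist of the sets $(A\times\{0\})\cup(B\times\{1\})$ such that $A\cup B\in K$ and, for all $a\in A$ and $b\in B$, either $a=b$ or $a\to b$. Then $\widehat K$ is a simplicial complex with $|\widehat K|=|K|\times I$. If $K$ is unimodular, then so is $\widehat K$.
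\end{lemma}

\begin{proof}
The family $\widehat K$ is closed under taking subsets, and its members lie in $|K|\times I$. Take $(x,t)\in|K|\times I$. Let $x=\sum_{i=0}^r\lambda_iv_i$ be the expression of $x$ with support in $K$, where all $\lambda_i>0$. A tournament without directed triangles is a linear order, so we may assume that $v_i\to v_j$ for $i<j$.

An expression of $(x,t)$ with support in $\widehat K$ projects to this expression of $x$. It is therefore given by splittings $\lambda_i=\lambda_i^0+\lambda_i^1$ into nonnegative parts such that $\sum_i\lambda^1_i=t$, and such that $\lambda_i^0>0$ and $\lambda_j^1>0$ imply $i\le j$. There is exactly one such splitting. It moves mass $t$ to level $1$, starting from the last vertex:
\[
\lambda^1_j+\dots+\lambda_r^1=\min(t,\ \lambda_j+\dots+\lambda_r)\quad\text{for all }j.
\]
This proves the first claim.

Every member of $\widehat K$ is contained in one of the form
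\[
\{(v_0,0),\dots,(v_j,0),(v_j,1),\dots,(v_r,1)\}.
\]
The differences of these points generate the same group as $(0,1)$ and the vectors $(v_i-v_0,0)$. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:pull}
Let $W$ be a set of vertices of a polytope $P$. Every triangulation $L$ of $X(W)$ is contained in a triangulation $T$ of $P$. If $P$ is a cube $Q_n$ and $L$ is unimodular, then $T$ can be chosen unimodular.
\end{lemma}

\begin{proof}
Fix a linear order on the vertices outside $W$. We define a family $T(G)$ for every face $G$ of $P$, by induction on the dimension. If $G\in X(W)$, then $T(G)$ is the restriction of $L$ to $G$. In particular, $T(\emptyset)=\{\emptyset\}$. Otherwise, let $p$ be the first vertex of $G$ outside $W$. Let $D$ be the union of the families $T(H)$ over the faces $H$ of $G$ that do not contain $p$, and put
\[
T(G)=D\cup\{\tau\cup\{p\}:\tau\in D\}.
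\]
We prove by induction that $T(G)$ is a triangulation of $G$ whose restriction to each face $H$ of $G$ is $T(H)$. This is clear for $G\in X(W)$, so assume that $G\notin X(W)$.

Let $H$ be a proper face of $G$. By induction, a member of $T(H')$ that lies in $H$ belongs to $T(H\cap H')$ for every proper face $H'$. So the members of $D$ that lie in $H$ are exactly the members of the families $T(H'')$ with $H''\subseteq H$ and $p\notin H''$. If $p\notin H$, they form $T(H)$. If $p\in H$, then $p$ is also the first vertex of $H$ outside $W$, and the definition of $T(H)$ shows again that $T(G)$ restricts to $T(H)$.

The vertex $p$ has only the trivial expression. Let $x\in G$ with $x\neq p$. An expression of $x$ with support in $T(G)$ has the form $x=(1-\mu)p+\mu y$, where $0<\mu\le1$ and $y$ is expressed with support in $D$. Then $y$ lies in a face that does not contain $p$, so $y$ is the last point of $G$ on the ray from $p$ through $x$. Conversely, this last point lies in a facet $H$ that does not contain $p$. Every expression of it is supported in $H$, and $D$ restricts to $T(H)$. So it has exactly one expression with support in $D$. Hence $x$ has exactly one expression with support in $T(G)$. This completes the induction, and we take $T=T(P)$.

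Finally, let $P=Q_n$, and let $\tau\in D$ be a nonempty unimodular simplex. Since $\tau$ lies in a face that does not contain $p$, some coordinate is constant on $\tau$ and differs by $1$ at $p$. Hence $\tau\cup\{p\}$ is unimodular. The last claim follows by induction.
\end{proof}

\begin{proposition}\label{prop:realize}
Let $W$ be a set of vertices of $Q_m$. Let $K$ be a triangulation of $X(W)$ whose edges are oriented so that no triangle of $K$ is a directed cycle. Then every polytope $P$ with a face $Q_m\times I$ has a triangulation $T$ such that $O(T)$ agrees with $K$ on the edges of $Q_m$ in $X(W)$. If $P=Q_{m+1}$ and $K$ is unimodular, then $T$ can be chosen unimodular.
\end{proposition}

\begin{proof}
The faces of $P$ in $X(W\times\{0,1\})$ are $G\times\{0\}$, $G\times\{1\}$, and $G\times I$ for $G\in X(W)$. By Lemma~\ref{lem:prism}, $\widehat K$ is a triangulation of $X(W\times\{0,1\})$. It contains $\{(u,0),(v,1)\}$ for every arc $u\to v$ of $K$. Now apply Lemma~\ref{lem:pull}.
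\end{proof}

\subsection{The tournament}
An \emph{affine plane} in $\F_8$ is a coset of a two-dimensional $\F_2$-subspace. Its four elements add up to zero. For $x\neq0$, put
\[
\Pi_x=\{x\}\cup\{y:x\to y\}=x\cdot\{1,\alpha^3,\alpha^5,\alpha^6\}.
\]

\begin{lemma}\label{lem:planes}
The sets $\Pi_x$ are exactly the affine planes that do not contain $0$. The three elements of $\Pi_x\setminus\{x\}$ form a directed triangle.
\end{lemma}

\begin{proof}
We have $\alpha^3=1+\alpha$, $\alpha^5=1+\alpha+\alpha^2$, and $\alpha^6=1+\alpha^2$. So $\Pi_1$ is the coset of $1$ modulo the span of $\alpha$ and $\alpha^2$. Moreover,
\[
\alpha^3\to\alpha^6\to\alpha^5\to\alpha^3,
\]
since the successive ratios are $\alpha^3,\alpha^6,\alpha^5$. Multiplication by $x$ is $\F_2$-linear and preserves the tournament \eqref{eq:tournament}. Hence each $\Pi_x$ is an affine plane of the stated form.

The seven sets $\Pi_x$ are distinct, because $x$ is the source of the tournament on $\Pi_x$. There are only seven affine planes that miss $0$, one for each two-dimensional subspace.
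\end{proof}

\begin{lemma}\label{lem:FH}
The partial orientation $F_H$ is frozen.
\end{lemma}

\begin{proof}
Let $u\to v$ be an arc of $F_H$, and put $x=s(u)$ and $y=s(v)$. By Lemma~\ref{lem:planes}, we can write $\Pi_x=\{x,y,z,w\}$ with $y\to z\to w\to y$. In particular,
\[
x\to z\to w\to y.
\]
Let $j$ be the coordinate with $\alpha^j=x+z$. It is not the direction of the edge $uv$, since $x+z\neq x+y$. Let $a$ and $b$ be obtained from $u$ and $v$ by changing the $j$-th coordinate. Then $u,a,b,v$ are the vertices of a square, and
\[
s(a)=z,\qquad s(b)=y+x+z=w.
\]
So $u\to a\to b\to v$ is a detour in $F_H$.
\end{proof}

\subsection{The complement of the Hamming code}
We call the three-dimensional faces in $X(S)$ \emph{blocks}.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item Every face in $X(S)$ lies in a block, and every square in $X(S)$ lies in exactly one block.
\item The syndrome maps the vertices of a block onto some $\Pi_x$. Two distinct vertices of the block have the same syndrome if and only if they are antipodal in the block.
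\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the face through a vertex $u$ with set of directions $J$, and let $U$ be the $\F_2$-span of $\{\alpha^j:j\in J\}$. The syndromes of the vertices of $G$ form the coset $s(u)+U$. So $G\in X(S)$ if and only if $s(u)\notin U$.

In that case $U$ lies in a two-dimensional subspace $U'$ that does not contain $s(u)$. The three nonzero elements of $U'$ give the directions of a block containing $G$. If $G$ is a square or a block, then $U'=U$ is forced. This proves (1).

The directions $i,j,l$ of a block satisfy $\alpha^i+\alpha^j+\alpha^l=0$, and no nonempty proper subsum vanishes. So (2) follows from Lemma~\ref{lem:planes}.
\end{proof}

If a block has syndromes $\Pi_x$, we call its two vertices of syndrome $x$ the \emph{poles}. They are antipodal.

\begin{proposition}\label{prop:K}
There is a unimodular triangulation $K$ of $X(S)$, with an orientation of its edges that extends $F_H$, such that no triangle of $K$ is a directed cycle.
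\end{proposition}

\begin{proof}
Consider a block with poles $p$ and $p'$. Choose coordinates on it so that $p=000$ and $p'=111$. Cut it into the six unimodular tetrahedra $\{\xi_i\ge \xi_j\ge \xi_l\}$, one for each order of the three coordinates. Each tetrahedron has vertex set $\{p,p',a,b\}$, where $ab$ is an edge of the block that avoids both poles.

By Lemma~\ref{lem:blocks}(1), the blocks cover all faces in $X(S)$, and two different blocks meet in at most an edge of $Q_7$. So the triangulations of the blocks fit together into a triangulation $K$ of $X(S)$.

If the ends of an edge of $K$ have different syndromes, orient it by \eqref{eq:tournament}. This extends $F_H$. By Lemma~\ref{lem:blocks}(2), the only other edges are the diagonals $pp'$, and we orient these arbitrarily.

In a tetrahedron $\{p,p',a,b\}$, the syndromes $s(a)$ and $s(b)$ lie in $\Pi_x\setminus\{x\}$, where $x=s(p)=s(p')$. So all four edges between $\{p,p'\}$ and $\{a,b\}$ point away from the poles. Whatever the directions of $pp'$ and $ab$, the tetrahedron contains no directed triangle.
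\end{proof}

\begin{corollary}[Theorem~\ref{thm:hamming}]
The partial orientation $F_H$ is frozen and is contained in $O(T)$ for a unimodular triangulation $T$ of $Q_8$.
\end{corollary}

\begin{proof}
Combine Lemma~\ref{lem:FH}, Proposition~\ref{prop:K}, and Proposition~\ref{prop:realize}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $Q_{n-1}=Q_7\times Q_{n-8}$. Let $Y$ be the set of vertices of $Q_{n-8}$ with an even number of ones, so $|Y|=k$. No two of them are adjacent. Hence $X(S\times Y)$ is the disjoint union of $k$ copies of $X(S)$, one over each $y\in Y$.

Choose a function $\varepsilon:Y\to\{+,-\}$. Triangulate the copy over $y$ by the complex $K$ of Proposition~\ref{prop:K}. Give it the orientation of that proposition if $\varepsilon(y)=+$, and the reverse orientation if $\varepsilon(y)=-$. Let $F_\varepsilon$ be the resulting set of arcs on the edges of $Q_{n-1}$. Reversing all arcs takes detours to detours, so $F_\varepsilon$ is frozen by Lemma~\ref{lem:FH}.

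By Proposition~\ref{prop:realize}, there is a unimodular triangulation $T_\varepsilon$ of $Q_n$ with $F_\varepsilon\subseteq O(T_\varepsilon)$. If $\varepsilon\neq\varepsilon'$, then $F_\varepsilon$ and $F_{\varepsilon'}$ contain opposite arcs. By Theorem~\ref{thm:frozen}(3), the $2^k$ triangulations $T_\varepsilon$ lie in different components, and none of these components contains a regular triangulation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faces}]
Identify the face with $Q_7\times I$. By Propositions~\ref{prop:K} and~\ref{prop:realize}, the polytope has a triangulation $T$ with $F_H\subseteq O(T)$. By Theorem~\ref{thm:frozen}(3), $T$ is not connected to a regular triangulation, and every polytope has a regular triangulation.

In a product of eight polytopes, take the product of one edge from each factor. In the permutohedron, take the face of an ordered set partition with eight parts of size two and all other parts of size one. In the Birkhoff polytope, take the block diagonal matrices with eight blocks of size two and all other blocks of size one. Each of these faces is affinely isomorphic to $Q_8$.
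\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
We use the following result of Santos \cite{S05}, which rests on work of Maclagan and Thomas \cite{MT}. The toric Hilbert scheme of a lattice point configuration has at least as many connected components as there are components of its flip graph that contain a unimodular triangulation.

Theorem~\ref{thm:main} gives $2^k$ such components. One more contains the triangulation of $Q_n$ cut out by the hyperplanes $\xi_i=\xi_j$, which is regular and unimodular.
\end{proof}

\section{Lawrence polytopes}\label{sec:lawrence}

In this section we prove Theorem~\ref{thm:few}. We turn some triangles of the complex $K$ into two-dimensional flats that lie in a hyperplane of $\R^5$. All other two-dimensional flats cross that hyperplane and impose no constraint.

\subsection{Triangles}
Let $K$ be the oriented complex constructed in Proposition~\ref{prop:K}. Let $\mathcal{T}$ be the set of triangles of $K$ that lie in squares of $X(S)$, and let $\mathcal{F}$ be the set of their oriented edges.

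Each of the $112$ vertices in $S$ has six neighbors in $S$, so $X(S)$ has $336$ edges. An edge with syndromes $x$ and $y$ lies in four squares of $X(S)$, one for each direction $j$ with $\alpha^j\notin\{x,y,x+y\}$. So $X(S)$ has $336$ squares, and $|\mathcal{T}|=672$.

\begin{lemma}\label{lem:triangles}
\begin{enumerate}
\item Every arc $u\to v$ in $\mathcal{F}$ lies in a triangle $\{u,w,v\}\in\mathcal{T}$ with $u\to w\to v$.
\item Every arc in $\mathcal{F}$ lies in at least two triangles of $\mathcal{T}$.
\item There are three pairwise disjoint triangles in $\mathcal{T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A square of $X(S)$ contains exactly one pole $p$ of its block, and $K$ cuts it along the diagonal through $p$. The syndromes of the other three vertices form a directed triangle. So we can name these vertices $a,b,c$, with $b$ opposite to $p$, in such a way that $a\to b\to c$. The pole has arcs to all three and is the only source of the square.

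The path $p\to a\to b$ proves (1) for the diagonal $p\to b$. The path $p\to b\to c$ proves (1) for the arc $p\to c$. By Lemma~\ref{lem:FH}, every arc of $F_H$ plays the role of $p\to c$ in some square. This proves (1).

A diagonal lies in both triangles of its square, and an edge of $X(S)$ lies in four squares. This proves (2).

A vertex lies in at most $\binom{6}{2}=15$ squares of $X(S)$, hence in at most $30$ triangles of $\mathcal{T}$. So a triangle meets at most $90$ triangles, and (3) follows since $672>180$.
\end{proof}

\subsection{The matrix}
Let $E\subseteq\R^5$ be the hyperplane on which the last coordinate vanishes. Choose a generic map $\gamma:S\to E$. For an arc $e=(u\to v)$ in $\mathcal{F}$, put $r_e=\gamma(v)-\gamma(u)$. For $t\in\mathcal{T}$, let $L_t$ be the two-dimensional subspace of $E$ spanned by the vectors of its three arcs.

Since $\dim E=4$ and $\gamma$ is generic, for $t\neq t'$ we have
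\begin{equation}\label{eq:meet}
L_t\cap L_{t'}=
\begin{cases}
\R r_e&\text{if $t$ and $t'$ share an arc $e$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Indeed, in the first case the four vertices are affinely independent. In the second case, two edges of $t$ and two edges of $t'$ form a forest, so their four vectors are linearly independent for generic $\gamma$.

\begin{lemma}\label{lem:functionals}
For each $t\in\mathcal{T}$ one can choose three linear functionals on $\R^5$ that vanish on $L_t$, so that the following hold.
\begin{enumerate}
\item The three functionals chosen for the same $t$ are linearly independent.
\item Any three of the functionals that are not all chosen for the same $t$ have linearly independent restrictions to $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many conditions, and each is Zariski open on the vector space of all choices. So it suffices to satisfy them one at a time. Condition (1) can be met because $L_t$ has codimension three in $\R^5$.

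For (2), the restriction of a functional chosen for $t$ can be any vector in the annihilator $N_t\subseteq E^*$ of $L_t$. The spaces $N_t$ are two-dimensional, and they are distinct by \eqref{eq:meet}. Name the three triangles $t_1,t_2,t_3$ so that $t_1\neq t_3$. Choose $\ell_1\in N_{t_1}\setminus N_{t_3}$, and choose $\ell_2\in N_{t_2}$ independent of $\ell_1$. Their span is two-dimensional and differs from $N_{t_3}$, so some $\ell_3\in N_{t_3}$ lies outside it.
\end{proof}

Let $\ell_1,\dots,\ell_N$ be the chosen functionals, where $N=3\cdot672=2016$. By Lemma~\ref{lem:triangles}(3) and \eqref{eq:meet}, they have no common nonzero kernel vector, even after one of them is deleted. Hence $x\mapsto(\ell_1(x),\dots,\ell_N(x))$ identifies $\R^5$ with a subspace of $\R^N$ that contains no coordinate vector. Let $A$ be a matrix with this subspace as its kernel. Then $A$ has no zero column, and $\Lambda(A)$ has $2N=4032$ vertices and dimension $2N-6=4026$.

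Under this identification, the flats are the intersections of kernels of the $\ell_i$. Each $L_t$ is a flat by Lemma~\ref{lem:functionals}(1). Each line $\R r_e$ with $e\in\mathcal{F}$ is a flat by Lemma~\ref{lem:triangles}(2) and \eqref{eq:meet}.

\subsection{The signature and the proof of Theorem~\ref{thm:few}}

\begin{lemma}\label{lem:signature}
There is a triangulating signature $\sigma$ of $A$ that chooses the ray of $r_e$ for every $e\in\mathcal{F}$.
\end{lemma}

\begin{proof}
No triangle $t\in\mathcal{T}$ is a directed cycle, so the vectors of its arcs have the form $r$, $r'$, $r+r'$. Choose a linear functional $\varphi_t$ on $L_t$ that is positive on these three vectors and vanishes on no one-dimensional flat in $L_t$. Define $\sigma$ on a one-dimensional flat $C$ as follows.
\begin{itemize}
\item If $C\not\subseteq E$, choose the ray with positive last coordinate.
\item If $C\subseteq L_t$, choose the ray on which $\varphi_t$ is positive.
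\item In all other cases, choose either ray.
\end{itemize}
The second rule is consistent. By \eqref{eq:meet}, a line in two spaces $L_t$ and $L_{t'}$ is $\R r_e$ for a common arc $e$, and both functionals are positive on $r_e$.

Let $L$ be a two-dimensional flat. It is the common kernel of three of the $\ell_i$. If they were all chosen for the same $t$, then $L=L_t$, and the chosen rays lie in the open half-plane $\varphi_t>0$. Otherwise $L\cap E$ is a line, by Lemma~\ref{lem:functionals}(2). Then all chosen rays in $L$ have positive last coordinate, except for at most one ray on that line. Finitely many such rays lie in an open half-plane. So $\sigma$ is triangulating.
\end{proof}

\begin{lemma}\label{lem:onecircuit}
If two triangulations $T$ and $T'$ of $\Lambda(A)$ differ by a flip, then $\sigma_T$ and $\sigma_{T'}$ differ on at most one one-dimensional flat.
\end{lemma}

\begin{proof}
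In \eqref{eq:flip} we have $Z^-=Z(c')$ for some $c'\in\ker A$ of minimal support. Suppose that $\sigma_T$ chooses the ray of $c$ and $\sigma_{T'}$ does not. Then $Z(c)$ belongs to $T$ and not to $T'$, so $Z(c')\subseteq Z(c)$. Since $c$ has minimal support, $\R c=\R c'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Call a triangulation $T$ of $\Lambda(A)$ \emph{positive} if $\sigma_T$ chooses the ray of $r_e$ for every $e\in\mathcal{F}$. The signature $\sigma$ of Lemma~\ref{lem:signature} and its opposite are both triangulating. By Theorem~\ref{thm:dictionary}, there is a positive triangulation and also one that is not positive. It remains to show that flips preserve positivity.

Suppose that $T$ is positive, that $T'$ is obtained from $T$ by a flip, and that $\sigma_{T'}$ chooses the ray of $-r_e$ for some $e\in\mathcal{F}$. By Lemma~\ref{lem:triangles}(1), we have $r_e=r_{e'}+r_{e''}$, where $e,e',e''$ are the three arcs of a triangle $t\in\mathcal{T}$. By Lemma~\ref{lem:onecircuit}, $\sigma_{T'}$ still chooses the rays of $r_{e'}$ and $r_{e''}$. The vectors $-r_e$, $r_{e'}$, $r_{e''}$ lie in the flat $L_t$ and add up to zero, so they do not lie in an open half-plane. This contradicts Theorem~\ref{thm:dictionary}. Hence the flip graph of $\Lambda(A)$ is disconnected.
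\end{proof}

\end{document}
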